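# Stable Riesz equilibria on spheres: optimal separation and Korevaar's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $d\ge2$ and $-2<s<d$. We prove that every local minimizer of the Riesz $s$-energy of $N$ points on $\mathbb S^d$ has separation distance and covering radius of order $N^{-1/d}$, and energy within $O(N^{1+s/d})$ of the minimum. For $0\le s<d-2$, separation was open even for global minimizers. We also prove Korevaar's conjecture that Fekete points on $\mathbb S^d$ have spherical cap discrepancy $O(N^{-1/d})$.

## 1. Introduction

Let $S=\mathbb S^d\subset\mathbb R^{d+1}$, with uniform probability measure $\sigma$. Put $g_s(z)=|z|^{-s}/s$ for $s\neq0$ and $g_0(z)=-\log|z|$. For $X=(x_1,\dots,x_N)\in S^N$ define
$$E(X)=\sum_{i\ne j}g_s(x_i-x_j),\qquad \operatorname{disc}(X)=\sup_{\text{caps }\Omega}\Big|\frac{\#(X\cap\Omega)}N-\sigma(\Omega)\Big|.$$
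Call $X$ **stable** if its points are distinct, the gradient of $E$ on $S^N$ vanishes at $X$, and the Hessian is positive semidefinite there. Every local minimizer is stable. (For $s<0$ its points are distinct because moving one of several coincident points by $\pm\tau$ lowers the mean of the two resulting energies by order $\tau^{|s|}\gg\tau^2$.)

### Previous results

The following results all concern global minimizers.

*Separation.* The optimal bound $|x_i-x_j|\ge cN^{-1/d}$ is known for $d-2\le s<d$, by work of Dahlberg [Da], Rakhmanov–Saff–Zhou [RSZ], Kuijlaars–Saff–Sun [KSS], Dragnev–Saff [DS] and Brauchart–Dragnev–Saff [BDS]. The maximum principles behind these proofs fail for $s<d-2$. For $0\le s<d-2$ the best recorded bound has order $N^{-1/(s+2)}$; see [DM] and [MM, §1]. The optimal bound in this range, which includes the logarithmic energy on every $\mathbb S^d$ with $d\ge3$, is listed as open in the 2026 paper [BKMS, §1.2].

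*Discrepancy.* Minimizers for $s=d-1$ are called Fekete points. For $d=2$ they solve Thomson's problem. Korevaar [Ko] conjectured in 1996 that their discrepancy is $O(N^{-1/d})$. The best known bound is Götz's $O(N^{-1/d}\log N)$ [Gö].

For other $s\ge0$, Brauchart obtained the decay exponent $\frac{d-s}{d(d-s+2)}$ (see [MM]). Marzo and Mas [MM], extending work of Wolff, obtained $\frac{2}{d(d-s+1)}$ for $s\le d-2$ and $\frac{2(d-s)}{d(d-s+4)}$ for $s>d-2$. For $(d,s)=(2,0)$ see also [LO]; we claim nothing new for global minimizers in that case.

### New results

**Theorem 1.** Let $d\ge2$ and $-2<s<d$. There are $c,C>0$, depending only on $d$ and $s$, such that every stable configuration $X$ of $N\ge2$ points satisfies:

(a) $|x_i-x_j|\ge cN^{-1/d}$ for $i\ne j$, and every cap of radius $CN^{-1/d}$ meets $X$;

(b) $E(X)\le\min_{S^N}E+CN^{1+s/d}$;

(c) $\operatorname{disc}(X)$ is at most $CN^{-1/d}$ if $s<d-1$, at most $CN^{-1/d}\log N$ if $s=d-1$, and at most $CN^{-(d-s)/d}$ if $s>d-1$.

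**Theorem 2 (Korevaar's conjecture).** If $d\ge2$, $s=d-1$ and $X$ is a global minimizer, then $\operatorname{disc}(X)\le C_dN^{-1/d}$.

### Method and credit

Boufadene and Vialard [BV] showed that the continuum Coulomb discrepancy has no spurious local minima. Their idea is to perturb a measure by heat flow and use the sign of the resulting change in energy. (See also [LR].)

For $N$ points, heat flow means independent Brownian motions. This gives $\sum_{i\neq j}\Delta g_s\ge0$ at a stable configuration, which is vacuous for $s\ge d-2$. We instead drive all the points by one rough, incompressible random field. This gives the heat-flow inequality for a different exponent (Proposition 5). Incompressibility also makes the inequality purely quadratic in the deviation from $\sigma$, even after localization. Combined with force balance, it propagates equidistribution from scale $1$ down to scale $N^{-1/d}$.

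Several ingredients have precedents:

- Such random fields form Kraichnan's model. Their action on Riesz energies in $\mathbb R^d$ is computed in [CM, CDG, GGM].
- Averaging a second variation over vector fields goes back to Lawson and Simons [LS].
- Induction on scales and local energy comparison are familiar for Coulomb gases [AS, RS].
- Section 4 is in the spirit of the commutator estimates of [HRS].

The proofs do not rely on results from these papers.

## 2. Notation and tools

Write $g=g_s$, $\beta=d-s$ and $z=x-y$. Implicit constants depend only on $d$, $s$ and the orders of derivatives and decay involved. Sums over scales run over powers of $2$. Let $\varepsilon$ be the power of $2$ with $\varepsilon\le N^{-1/d}<2\varepsilon$. Put
$$\mu=\frac1N\sum_i\delta_{x_i},\qquad f=\mu-\sigma,\qquad \langle k;F,F'\rangle=\iint_{x\ne y}k\,dF(x)\,dF'(y),\qquad\langle k\rangle=\langle k;f,f\rangle .$$
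With $I=\int g\,d\sigma(y)$, we have $\langle g\rangle=N^{-2}E(X)-I$. The $r$-neighbourhood of a set $\Omega\subset S$ is denoted $\Omega_r$.

Fix a smooth $\theta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\theta_r=\theta(|z|/r)$ and $\zeta_r=\theta_r-\theta_{r/2}$.

A function, vector field or kernel has **size $a$ at scale $r$** if its derivatives of each order $j\ge0$ are $\lesssim ar^{-j}$. It is a **bump** if, for some centre $p$ and every $A$, these bounds hold with the extra factor $(1+|x-p|/r)^{-A}$. A **double bump** is a kernel with such a factor in both variables.

We use two standard facts.

**(F1)** [DX, §2.6] Let $\omega$ be smooth and supported in $[1/2,2]$, and let $\rho\le1$. The operator multiplying spherical harmonics of degree $k$ by $\omega(\rho k)$ has a kernel whose $j$-th derivatives are $O(\rho^{-d-j}(1+|z|/\rho)^{-A})$, for all $j$ and $A$. Each constant depends on $\omega$ only through finitely many derivatives.

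**(F2)** The operator $G\varphi=\int g(\cdot-y)\varphi(y)\,d\sigma(y)$ acts on harmonics of degree $k\ge1$ as multiplication by
$$c_{d,s}\,\Gamma(k+s/2)/\Gamma(k+d-s/2)>0.$$
See [MM, §2.1] for $s\ge0$. The range $-2<s<0$ follows by analytic continuation.

Choose $\omega$ with $\sum_{\rho\le1}\omega(\rho k)^2=1$ for all $k\ge1$, and call the corresponding operators $P_\rho$. Set $m=4d$, $M=m+d+\beta$, and
$$b(\rho)=\|P_\rho f\|_\infty,\qquad B(\ell)=\sup_{\rho\le1\text{ dyadic}}\ b(\rho)\min\{(\rho/\ell)^\beta,(\rho/\ell)^M\}.$$
Then $b(\rho)\lesssim\rho^{-d}$ and $B(\ell/2)\le2^MB(\ell)$. Our main goal is $B(\varepsilon)\lesssim1$.

**Lemma 3.** Let $\ell\le r\lesssim1$ and $B=B(\ell)$.

(a) A bump $\varphi$ of size $1$ at scale $r$ satisfies $|f(\varphi)|\lesssim r^d(\ell/r)^\beta B$.

(b) A double bump $k$ of size $1$ at scale $r$ satisfies $|\iint k\,df\,df|\lesssim r^{2d}(\ell/r)^{2\beta}B^2$. If instead $k$ has size $1$ at scale $r$ and is supported in $\{x\in\Omega,\ |z|\lesssim r\}$, the bound is $\sigma(\Omega_r)\,r^d(\ell/r)^{2\beta}B^2$.

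(c) For $i\ge1$, the function $\int(1-\theta_r)\nabla^ig\,df(y)$ has size $\ell^\beta r^{-i}B$ at scale $r$.

*Proof.* Since $f(1)=0$, we have $f(\varphi)=\sum_\rho\int P_\rho f\,P_\rho\varphi\,d\sigma$. By (F1) applied to $P_\rho$ and to $P_\rho\Delta^{-j}$,
$$\|P_\rho\varphi\|_1\lesssim r^d\min(1,\rho/r)^{2j}.$$
Also $b(\rho)\le B(\ell/\rho)^\beta$ for $\rho\ge r$, and $b(\rho)\le B(\ell/r)^\beta(r/\rho)^M$ for $\rho<r$. Taking $2j>M$ and summing gives (a).

For (b), apply (a) in each variable, using a partition of unity at scale $r$ for the second statement. For (c), write $1-\theta_r=\sum_{r'>r}\zeta_{r'}$ and apply (a) to each piece and its $x$-derivatives. ∎

The next lemma needs only a fixed number of derivatives. For a finite signed measure $F$ on $S$, put $Q_r(F)=\iint e^{-|z|/r}dF\,dF$, diagonal included.

**Lemma 4.** We have $Q_r(F)\ge0$. If $r\le2$, and $k$ is supported in $|z|\le2r$ with $|\nabla^jk|\lesssim r^{-j}$ for $j\le m$, then $|\iint k\,dF\,dF|\lesssim Q_r(F)$.

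*Proof.* Extend $k$ to $\mathbb R^{d+1}\times\mathbb R^{d+1}$ by radial projection, cutting off within distance $r/4$ of $S$ in each variable. Rescale so that $r=1$. The Fourier transform of $e^{-|z|}$ gives $Q_1(F)=c\|F\|^2_{H^{-(d+2)/2}}$ with $c>0$.

By Schur's test, the kernel $(1-\Delta_x)^d(1-\Delta_y)^dk$ defines a bounded operator on $L^2$. Hence the form is bounded by $C\|F\|^2_{H^{-2d}}\lesssim Q_1(F)$. ∎

## 3. First and second variations

From now on $X$ is stable. For a smooth tangent field $v$, put $V=v(x)\cdot\nabla_x+v(y)\cdot\nabla_y$. Thus $Vg=\nabla g(z)\cdot(v(x)-v(y))$. Differentiating $E$ along the flow of $v$ gives
$$\langle Vg;\mu,\mu\rangle=0,\qquad\langle V^2g;\mu,\mu\rangle\ge0.\tag{1}$$
Moreover,
$$\int Vg\,d\sigma(y)=-G(\operatorname{div}v)(x),\qquad\text{and}\qquad\int V^2g\,d\sigma(y)=0\ \text{ if }\operatorname{div}v=0.\tag{2}$$
To prove (2), replace $|z|^2$ by $|z|^2+\delta$ in $g$, integrate by parts, and let $\delta\to0$. The integrands on the left are dominated by $C_v|z|^{-s}$.

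### Force balance

By (1) and (2), $\langle Vg\rangle=2f(G\operatorname{div}v)$. Take
$$v=\rho^{d+\beta}\,\nabla(G\Delta)^{-1}P_\rho\delta_p .$$
Then $\langle Vg\rangle=2\rho^{d+\beta}P_\rho f(p)$. By (F1), (F2) and Stirling's formula, $v$ is a bump of size $\rho$ at scale $\rho$.

Call a tangent field a **$\rho$-field** if it has size $\rho$ at scale $\rho$ and is supported in a cap of radius $\rho$. A partition of unity writes $v$ as a combination of $\rho$-fields with coefficients bounded in $\ell^1$. Therefore
$$\rho^{d+\beta}b(\rho)\lesssim\sup_{\rho\text{-fields }v}|\langle Vg\rangle|.\tag{3}$$

### Averaging the second variation

Fix $t$ with
$$\max(0,s)<t<\min(d,s+2),\qquad\text{and put }\ \xi=s+2-t\in(0,2).$$
For $\Psi\in C^\infty(\mathbb R^{d+1})$ and a triple $\alpha$ of coordinate indices, define $v_\alpha$ by $v_\alpha\cdot e=(e\wedge x\wedge\nabla\Psi)_\alpha$. This is the cross product $x\times\nabla\Psi$ in those three coordinates. It is divergence free and tangent to all spheres centred at $0$, so its flow preserves $\sigma$.

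For a symmetric kernel $\Xi$ on $\mathbb R^{d+1}$, define a matrix kernel $K$ by
$$e\cdot K(x,y)e'=\sum_{k,l}\partial_{x_k}\partial_{y_l}\Xi(x,y)\;(e\wedge x\wedge e_k)\cdot(e'\wedge y\wedge e_l).$$
Put $D(x)=K(x,x)$ and
$$W[\Xi]=\nabla^2g(z):\big(D(x)+D(y)-K(x,y)-K(y,x)\big)+\nabla g(z)\cdot\big(\operatorname{div}D(x)-\operatorname{div}D(y)\big).\tag{4}$$
The map $\Xi\mapsto W[\Xi]$ is linear. If $\Xi=\Psi\otimes\Psi$, then $K=\sum_\alpha v_\alpha(x)\otimes v_\alpha(y)$. Since $(v_\alpha\cdot\nabla)v_\alpha=\operatorname{div}(v_\alpha\otimes v_\alpha)$, we get $W[\Xi]=\sum_\alpha V_\alpha^2g$. By (1) and (2), $W=W[\Xi]$ then satisfies
$$\int W\,d\sigma(y)=0,\qquad\langle W\rangle=\langle W;\mu,\mu\rangle\ge0.\tag{5}$$

Let $\chi$ be smooth. The kernel $\Xi_\rho=\chi(x)\chi(y)e^{-|z|^2/\rho^2}$ is a Gaussian mixture over $q$ of the kernels $\Psi\otimes\Psi$ with $\Psi=\chi\cos(q\cdot x)$ and $\Psi=\chi\sin(q\cdot x)$. So (5) holds for $\Xi_\rho$. We claim that it also holds for
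$$\Xi=\int_0^\ell\rho^{2+\xi}\,\Xi_\rho\,\frac{d\rho}\rho=\chi(x)\chi(y)\Big(c_\xi|z|^{2+\xi}+\ell^{2+\xi}\Lambda(|z|^2/\ell^2)\Big).\tag{6}$$
Here $c_\xi=\int_0^\infty\rho^{1+\xi}(e^{-1/\rho^2}-1+\rho^{-2})\,d\rho>0$, and
$$\Lambda(u)=\frac1{2+\xi}-\frac u\xi-\int_1^\infty\rho^{1+\xi}\big(e^{-u/\rho^2}-1+u/\rho^2\big)\,d\rho$$
is smooth on $[0,\infty)$, with derivatives of polynomial growth.

To prove the claim, note that on the diagonal $\partial_{x_k}\partial_{y_l}\Xi_\rho=2\rho^{-2}\chi^2\delta_{kl}+\partial_k\chi\,\partial_l\chi$. Also, the first bracket in (4) is a mixed second difference of $K$. Hence, for $\rho\le\ell$,
$$\rho^2|W[\Xi_\rho]|\le C_{\chi,\ell}|z|^{-s-2}\min(1,|z|^2/\rho^2).$$
The integral of this bound against $\rho^{\xi}\,d\rho/\rho$ is $O(|z|^{-t})$, which is integrable on $S$. Fubini's theorem proves the claim.

**Proposition 5 (heat-flow inequality).** Let
$$H=\Delta_S\,g_{t-2}=-(d-t)|z|^{-t}+\tfrac{2d-t}4|z|^{2-t}.$$
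Then $W[|z|^{2+\xi}]=2(d-1)(2+\xi)H$ on $S\times S$, and $\langle H;\mu,\mu\rangle\ge0$.

*Proof.* Put $u=|z|^2$ and $\hat z=z/|z|$. On functions of $u$, the spherical Laplacian is $u(4-u)\partial_u^2+d(2-u)\partial_u$. This gives the formula for $H$.

For $\Xi=|z|^{2+\xi}$ we have
$$\partial_{x_k}\partial_{y_l}\Xi=-(2+\xi)|z|^\xi(\delta_{kl}+\xi\hat z_k\hat z_l),$$
so $D=0$. For $j$-vectors $a,a'$ one has $\sum_k(a\wedge e_k)\cdot(a'\wedge e_k)=(d+1-j)\,a\cdot a'$. Also $\hat z\wedge x=\hat z\wedge y$ has squared norm $1-u/4$, and $x\cdot y=1-u/2$. With $c'=(d-1)(2+\xi)$, it follows that
$$\hat z\cdot K\hat z=-c'|z|^\xi(1-u/4),\qquad\operatorname{tr}K=-c'|z|^\xi\big(d(1-u/2)+\xi(1-u/4)\big).$$
Since $\nabla^2g=|z|^{-s-2}((s+2)\hat z\otimes\hat z-\mathrm{Id})$, we obtain
$$W[\Xi]=-2\nabla^2g:K=2c'|z|^{-t}\big(t(1-u/4)-d(1-u/2)\big)=2c'H.$$

Now take $\chi=1$ in (6). Clearly $W[1]=0$. Also $W[|z|^2]=-2W[x\cdot y]=0$, because linear $\Psi$ generate rotations. So the $\Lambda$-term contributes $O(\ell^{\xi-2})$ at each fixed pair $x\ne y$. Letting $\ell\to\infty$ in (5) proves the inequality. ∎

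**Corollary 6.** As $N\to\infty$, $B(1)\to0$ uniformly over stable configurations.

*Proof.* Let $\mu_\infty$ be a weak limit of empirical measures of stable configurations with $N\to\infty$. For $T>0$ the kernel $\min(-H,T)$ is continuous, and Proposition 5 gives $\iint\min(-H,T)\,d\mu\,d\mu\le T/N$. Hence $\iint(-H)\,d\mu_\infty d\mu_\infty\le0$. In particular, $\mu_\infty$ has finite $t$-energy.

For such a measure, the energies of $|z|^{-t}$ and $|z|^{2-t}$ equal their spherical harmonic expansions. (Replace $x\cdot y$ by $q\,x\cdot y$ and let $q\uparrow1$. For each kernel, the eigenvalues of positive degree converge monotonically.)

Since $t<d$, the identity $H=\Delta_Sg_{t-2}$ holds in the sense of distributions. By (F2), $-H$ has eigenvalue $0$ on constants and positive eigenvalues in all other degrees. Thus $\mu_\infty=\sigma$.

Consequently $b(\rho)\to0$ for each fixed $\rho$. The bound $\rho^Mb(\rho)\lesssim\rho^{M-d}$ controls the remaining scales. ∎

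## 4. Stability controls the local energy

Fix $p\in S$ and a dyadic $\ell\in[\varepsilon,1]$, and assume $B=B(\ell)\le1$. Put
$$\chi(x)=\exp\Big(-\sqrt{1+|x-p|^2/\ell^2}\Big),\qquad F=\chi f,\qquad\kappa=(\varepsilon/\ell)^{d-t}.$$
Then $|\nabla^j\chi|\lesssim\ell^{-j}\chi$. By Lemma 3, $\int\chi\,d(\mu+\sigma)\lesssim\ell^d$. Define the finite, nonnegative quantity
$$\mathcal E=\int_\varepsilon^\infty r^{-t}Q_r(F)\frac{dr}r+\big\langle|z|^{-t}\mathbf 1_{|z|\le2\varepsilon};\chi\mu,\chi\mu\big\rangle .$$

**Lemma 7.** (a) $\langle|z|^{-t};F,F\rangle\ge c\,\mathcal E-C\ell^{2d-t}\kappa$.

(b) Let $\eta>0$ be fixed. Suppose $|\nabla^jk|\lesssim(|z|/\ell)^\eta|z|^{-t-j}$ for $j\le m$ and $0<|z|\le2\ell$. Then for every dyadic $\lambda\in[\varepsilon,\ell]$,
$$|\langle k\theta_\lambda;F,F\rangle|\lesssim(\lambda/\ell)^\eta\,(\mathcal E+\ell^{2d-t}\kappa).$$

*Proof.* (a) Write $|z|^{-t}=c_t\int_0^\infty r^{-t}e^{-|z|/r}\,dr/r$. The part $r>\varepsilon$ gives the first term of $\mathcal E$, minus a diagonal term of order $\varepsilon^{-t}N^{-1}\ell^d\lesssim\ell^{2d-t}\kappa$.

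The part $r<\varepsilon$ is a nonnegative kernel $J$ with $J\gtrsim|z|^{-t}$ for $|z|\le2\varepsilon$, and $\int J\,d\sigma(y)\lesssim\varepsilon^{d-t}$. Expand $F=\chi\mu-\chi\sigma$. The $\mu\otimes\mu$ term controls the second term of $\mathcal E$. The other terms are $O(\varepsilon^{d-t}\ell^d)=O(\ell^{2d-t}\kappa)$.

(b) Write $\theta_\lambda=\theta_\varepsilon+\sum_{\varepsilon<r\le\lambda}\zeta_r$. For the first piece, expand $F$ as above and take absolute values. For the others, Lemma 4 gives
$$|\langle k\zeta_r;F,F\rangle|\lesssim(r/\ell)^\eta r^{-t}Q_{r'}(F)\qquad\text{for all }r'\in[r,2r].$$
Average over $r'$ and sum over $r$. ∎

**Proposition 8.** There is a constant $C_0$ such that, if $\ell\ge C_0\varepsilon$, then $\mathcal E\lesssim\ell^{2d-t}(B^2+\kappa)$.

*Proof.* Let $W=W[\Xi]$, with $\Xi$ as in (6). Write $\Xi=\Xi'+\Xi''$ for the two terms there, and $K',K''$ for the corresponding matrix kernels.

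*The region $|z|\le2\ell$.* The kernel $K'$ vanishes on the diagonal, so $W[\Xi']=-2\nabla^2g:K'$. The terms in which no derivative falls on $\chi$ are computed in Proposition 5. Every other term gains a factor $|z|/\ell$.

The kernel $K''$ is smooth, and $|\nabla^jK''|\lesssim\ell^{\xi-j}\chi(x)\chi(y)$ in this region. The two brackets in (4) vanish on the diagonal to second and first order respectively. Hence
$$|\nabla^jW[\Xi'']|\lesssim\chi(x)\chi(y)\,\ell^{\xi-2}|z|^{-s-j}=\chi(x)\chi(y)\,(|z|/\ell)^{2-\xi}|z|^{-t-j}.$$
Altogether,
$$W=\chi(x)\chi(y)\,(-c_1|z|^{-t}+k)\qquad\text{for }|z|\le2\ell,$$
where $c_1>0$, and $k$ satisfies the hypothesis of Lemma 7(b) for all $j$, with $\eta=\min(1,2-\xi)$.

*The region $|z|\ge\ell$.* Put $W_{\rm far}=(1-\theta_\ell)\big(W+c_1\chi(x)\chi(y)|z|^{-t}\big)$. All terms not involving $D$ are double bumps of size $\ell^{-t}$ at scale $\ell$, because $\chi$ decays exponentially. By Lemma 3(b) they contribute $O(\ell^{2d-t}B^2)$ to $\langle W_{\rm far}\rangle$. By symmetry, the remaining terms contribute
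$$2\int\Big(D(x):\int(1-\theta_\ell)\nabla^2g\,df(y)+\operatorname{div}D(x)\cdot\int(1-\theta_\ell)\nabla g\,df(y)\Big)df(x).$$
Here $D$ is a bump of size $\ell^\xi$ at scale $\ell$. By Lemma 3(c), the integrand is a bump of size $\ell^{\xi+\beta-2}B=\ell^{d-t}B$. Lemma 3(a) now gives $|\langle W_{\rm far}\rangle|\lesssim\ell^{2d-t}B^2$.

*Absorption.* Let $\lambda=\ell/C_0$, with $C_0$ dyadic. By (5),
$$c_1\langle|z|^{-t};F,F\rangle\le\langle k\theta_\lambda;F,F\rangle+\langle k(\theta_\ell-\theta_\lambda);F,F\rangle+\langle W_{\rm far}\rangle .$$
The kernel $\chi(x)\chi(y)k(\theta_\ell-\theta_\lambda)$ is a double bump of size $\ell^{-t}$ at scale $\ell$, with constants depending on $C_0$. Lemmas 3 and 7 give
$$\mathcal E\le C\,C_0^{-\eta}\,\mathcal E+C'(C_0)\,\ell^{2d-t}(B^2+\kappa),$$
where $C$ is independent of $C_0$. Choose $C_0$ so that $C\,C_0^{-\eta}\le1/2$. ∎

## 5. Force balance closes the estimate

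**Proposition 9.** There is $C_1\ge1$ such that, if $\ell\in[C_0\varepsilon,1]$ is dyadic and $B=B(\ell)\le1$, then
$$B\le C_1\big(B^2+(\varepsilon/\ell)^{d-t}\big).$$

*Proof.* Let $v$ be a $\rho$-field. Put $R=\max(\rho,\ell)$ and $T=(R/\rho)^m$. We claim that
$$|\langle Vg\rangle|\lesssim TR^d\ell^\beta(B^2+\kappa).\tag{7}$$
For $|z|\le2R$ and $j\le m$ we have $|\nabla^jVg|\lesssim T|z|^{-s-j}$. If $\rho\ge\ell$, this holds for every $j$, with $T=1$. We split the kernel into three ranges.

*(i) Short range: $\theta_\ell Vg$.* Use a partition of unity in $x$ at scale $\ell$. There are $O((R/\ell)^d)$ nonzero pieces. Divide each by $\chi(x)\chi(y)$, with $\chi$ centred on that piece. Since
$$|z|^{-s}=\ell^{t-s}(|z|/\ell)^{t-s}|z|^{-t},$$
Lemma 7(b) applies with $\eta=t-s$ and $\lambda=\ell$. With Proposition 8, it bounds each piece by $CT\ell^{2d-s}(B^2+\kappa)$. The sum satisfies (7).

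*(ii) Middle range: $\zeta_rVg$ with $\ell<r\le R$.* These terms occur only if $\rho>\ell$. By Lemma 3(b), each is $O(R^dr^\beta(\ell/r)^{2\beta}B^2)$. Their sum is $O(R^d\ell^\beta B^2)$.

*(iii) Long range.* We have
$$\langle(1-\theta_R)Vg\rangle=2f(v\cdot U),\qquad U=\int(1-\theta_R)\nabla g\,df(y).$$
By Lemma 3(c), $U$ has size $\ell^\beta B/R$ at scale $R$. If $\rho\ge\ell$, Lemma 3(a) gives $|f(v\cdot U)|\lesssim R^d\ell^\beta(\ell/R)^\beta B^2$.

If $\rho<\ell$, centre $\chi$ on the support of $v$ and put $\varphi=v\cdot U/\chi$. Then $|\nabla^j\varphi|\lesssim T\ell^{\beta-j}B$ for $j\le m$. Some $r\in[\ell,2\ell]$ satisfies $Q_r(F)\lesssim\ell^t\mathcal E$. Lemma 4 for the kernel $\varphi\otimes\varphi$ gives
$$|f(v\cdot U)|=|F(\varphi)|\lesssim T\ell^\beta B\,(\ell^t\mathcal E)^{1/2}\lesssim T\ell^{d+\beta}(B^2+\kappa).$$

This proves (7). By (3), $b(\rho)\lesssim(\ell/\rho)^\beta(B^2+\kappa)$ for $\rho\ge\ell$. For $\rho<\ell$ the same bound holds with exponent $m+d+\beta=M$ in place of $\beta$. These two bounds are the assertion. ∎

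## 6. Proof of Theorem 1

Put $\delta=2^{-M}/(2C_1)$. Choose a dyadic $C_2\ge C_0$ with $2C_1C_2^{t-d}\le\delta$. By Corollary 6, there is $N_0$ such that $B(1)\le\delta$ and $C_2\varepsilon\le1$ whenever $N\ge N_0$.

Suppose that $\ell\ge C_2\varepsilon$ and $B(2\ell)\le\delta$. Then $B(\ell)\le1/(2C_1)$, and Proposition 9 improves this to
$$B(\ell)\le2C_1(\varepsilon/\ell)^{d-t}\le\delta.$$
By induction, $B(C_2\varepsilon)\le\delta$. Hence
$$B(\varepsilon)\lesssim1.\tag{8}$$
For $N<N_0$, (8) is trivial. From now on we use Lemma 3 with $\ell=\varepsilon$.

**(a)** Let $N\ge N_0$, and apply Proposition 8 with $\ell=C_2\varepsilon$ and $p=x_i$. If $0<|x_i-x_j|\le2\varepsilon$, then
$$N^{-2}|x_i-x_j|^{-t}\lesssim\mathcal E\lesssim\varepsilon^{2d-t}.$$
Since $t>0$, this gives $|x_i-x_j|\gtrsim\varepsilon$. For $N<N_0$, use Proposition 5 and the bound $-H\ge c|z|^{-t}-C$.

Suppose a cap of radius $r\ge\varepsilon$ misses $X$. A standard nonnegative bump supported in it has $|f(\varphi)|\gtrsim r^d$. Lemma 3(a) then forces $r\lesssim\varepsilon$.

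**(b)** View $g$ as a function of $|z|$, and put $g^\sharp=\theta_\varepsilon g(\varepsilon)+(1-\theta_\varepsilon)g$. By separation, $\langle g-g^\sharp\rangle=O(\varepsilon^\beta)$.

Decompose the radial derivative of $g^\sharp$ using the $\zeta_r$, and integrate. This gives $g^\sharp=\text{const}+\sum_{\varepsilon\le r\le2}k_r$, where $k_r$ has size $r^{-s}$ at scale $r$ and is supported in $|z|\le2r$. By Lemma 3(b) and $f(1)=0$,
$$\Big|\iint g^\sharp\,df\,df\Big|\lesssim\sum_{r\ge\varepsilon}r^\beta(\varepsilon/r)^{2\beta}\lesssim\varepsilon^\beta.$$
Removing the diagonal, we obtain
$$N^{-2}E(X)-I=-g(\varepsilon)/N+O(\varepsilon^\beta).\tag{9}$$
A global minimizer is stable, so it also satisfies (9). Subtracting proves (b), since $N^2\varepsilon^\beta\le N^{1+s/d}$.

**(c)** Given a cap $\Omega$, choose $\varphi_-\le\mathbf 1_\Omega\le\varphi_+$ of size $1$ at scale $\varepsilon$, both equal to $\mathbf 1_\Omega$ outside a $C\varepsilon$-neighbourhood of $\partial\Omega$. Since $P_\rho$ kills constants, (F1) gives, for $\rho\ge\varepsilon$,
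$$|P_\rho\varphi_\pm(x)|\lesssim(1+\operatorname{dist}(x,\partial\Omega)/\rho)^{-2}.$$
So $\|P_\rho\varphi_\pm\|_1\lesssim\rho$. For $\rho<\varepsilon$ and $j\ge1$,
$$\|P_\rho\varphi_\pm\|_1\lesssim\rho^{2j}\|\Delta^j\varphi_\pm\|_1\lesssim\varepsilon(\rho/\varepsilon)^{2j}.$$
Taking $2j>M$ and using (8), we find
$$\operatorname{disc}(X)\lesssim\varepsilon+\sum_{\varepsilon\le\rho\le1}\rho\,b(\rho).\tag{10}$$
Inserting $b(\rho)\lesssim(\varepsilon/\rho)^\beta$ proves (c). ∎

## 7. Proof of Theorem 2

Now $s=d-1$, so $\beta=1$, and $X$ is a global minimizer. By (10), it suffices to prove
$$b(\rho)\lesssim(\varepsilon/\rho)^{9/8}\qquad(\varepsilon\le\rho\le1).\tag{11}$$
We will show that the short-range forces act, on average, as a constant pressure. A constant pressure contributes nothing to (3).

Put $L=(\rho/\varepsilon)^{1/4}$. By (8) we may assume that $L$ is large. Let $\lambda$ be dyadic and within a factor $2$ of $L^2\varepsilon$, and set
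$$R=L^3\varepsilon,\qquad g^\lambda=g\theta_\lambda,\qquad\mathrm{err}=\varepsilon R^d/L.$$
Call a diffeomorphism $\Phi$ of $S$ **tame** if it preserves $\sigma$ and the derivatives of $\Phi^{\pm1}$ of each order are $\lesssim1$. Then $\Phi(X)$ is separated, and $f'=\Phi_*f$ satisfies the same bump estimates as $f$.

### Two preliminary bounds

Suppose $k$ is supported in $\{x\in\Omega,\ |z|\lesssim\lambda\}$, and $|\nabla^jk|\lesssim|z|^{-s-j}$ for all $j$. Then
$$|\langle k;f,f\rangle|+|\langle k;f',f'\rangle|\lesssim\varepsilon\,\sigma(\Omega_\lambda),\qquad|\langle k;f,f'\rangle|\lesssim\varepsilon\,\sigma(\Omega_\lambda)+\Pi.\tag{12}$$
Here $\Pi=N^{-2}\sum|x-y|^{-s}$, summed over $x\in X\cap\Omega$ and $y\in\Phi(X)$ with $|x-y|\le2\varepsilon$.

Indeed, by Lemma 3(b) and its proof, each piece $k\zeta_r$ with $r>\varepsilon$ contributes $O(\sigma(\Omega_\lambda)\varepsilon^2/r)$. For the piece $k\theta_\varepsilon$, take absolute values and use separation. This bounds everything except the cross pairs, which give $\Pi$.

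Next put $h_r=\int(1-\theta_r)g\,df(y)$. We claim that
$$h_\lambda\text{ has size }\varepsilon\log L\text{ at scale }\lambda.\tag{13}$$
Dyadic decomposition and Lemma 3(a) give $|\nabla^jh_r|\lesssim\varepsilon r^{-j}$ for $j\ge1$ and $r\ge\varepsilon$. They also give $|h_\lambda-h_\varepsilon|\lesssim\varepsilon\log L$. It remains to show that $|h_\varepsilon|\lesssim\varepsilon$.

By minimality, $U_i=\sum_{j\ne i}g(\cdot-x_j)$ attains its minimum at $x_i$. Thus $U_i(x_i)\le\int U_i\,d\sigma\le NI$, and so $h_\varepsilon(x_i)\le C\varepsilon$.

Summing $U_i(x)\ge U_i(x_i)$ over $i$ and using (9), we get $\int g(x-y)\,d\mu(y)\ge I-C\varepsilon$ for every $x$. Hence $h_\varepsilon(x)\ge-C\varepsilon$ whenever $\operatorname{dist}(x,X)\ge c\varepsilon$.

By Theorem 1(a), every cap of radius $C\varepsilon$ contains points of both kinds, if $c$ is small. Since $|\nabla h_\varepsilon|\lesssim1$, (13) follows.

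### Replacing a patch

A **window** is a function $\psi:S\to[0,1]$ with the following properties:

- it has size $1$ at scale $\lambda$;
- it is supported in a cap of radius $\lesssim R$;
- its **layer** $\Omega=\{0<\psi<1\}_{4\lambda}$ satisfies $\sigma(\Omega_\lambda)\lesssim R^d/L$.

Composition with a tame map takes windows to windows. Put
$$e(\psi)=\langle\psi(x)g^\lambda\rangle,\qquad e_\Phi(\psi)=\langle\psi(x)g^\lambda;f',f'\rangle .$$

**Lemma 10.** For every window $\psi$ and tame $\Phi$, we have $e(\psi)\le e_\Phi(\psi)+C\,\mathrm{err}$.

*Proof.* Let $O$ be a Haar-random rotation conditioned on $\|O-\mathrm{Id}\|\le\varepsilon$. For each $y$, the point $Oy$ lies within $\varepsilon$ of $y$ and has density $\lesssim\varepsilon^{-d}$. Since $s<d$, separation shows that $\Pi$, formed with $O\Phi$ and the layer $\Omega$, has expectation $O(\varepsilon\,\sigma(\Omega_\lambda))=O(\mathrm{err})$.

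Moreover, $\psi\circ O-\psi$ is supported in $\Omega$. So (12) gives $e_{O\Phi}(\psi)=e_\Phi(\psi\circ O)=e_\Phi(\psi)+O(\mathrm{err})$. Replacing $\Phi$ by a suitable $O\Phi$, we may assume that $\Pi\lesssim\mathrm{err}$ and $X\cap\Phi(X)=\emptyset$.

*The competitor.* Form a random set $Z$ by keeping each $x\in X$ with probability $1-\psi(x)$ and each $y\in\Phi(X)$ with probability $\psi(y)$, all independently. Put
$$n=\#Z,\qquad f_Z=\frac1N\sum_{x\in Z}\delta_x-\sigma,\qquad\nu=\psi\,(f'-f),\qquad F=f+\nu.$$
By independence, $\mathbb E\langle g;f_Z,f_Z\rangle=\langle g;F,F\rangle$. Also
$$\langle g;f_Z,f_Z\rangle=N^{-2}\big(E(Z)-In^2\big)+I(1-n/N)^2\ge N^{-2}\mathcal M(n),$$
where $\mathcal M(n)=\min_{S^n}E-In^2$.

We claim that $\mathcal M(n)\ge\mathcal M(N)-CN\varepsilon|n-N|$ for $n\le2N$. If $n\le N$, adding independent uniform points gives $\mathcal M(N)\le\mathcal M(n)$. If $n\ge N$, write $E(X)=N(N-1)(I+a)$, so that $a=O(\varepsilon)$ by (9). Averaging over $N$-point subsets gives $\mathcal M(n)\ge n(n-1)a-In$, with equality at $n=N$. The claim follows.

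By Lemma 3(a), $|\mathbb En/N-1|=|\nu(1)|\lesssim R^dL^{-2}$. By separation, $\operatorname{Var}n\lesssim NR^d$, so $N^{-1}(\operatorname{Var}n)^{1/2}\lesssim R^dL^{-3d/2}$. Therefore
$$\langle g;F,F\rangle\ge\langle g\rangle-C\,\mathrm{err}.\tag{14}$$

*Long range.* We have
$$\langle g-g^\lambda;F,F\rangle-\langle g-g^\lambda\rangle=\nu(2h_\lambda+h'),\qquad h'=\int(g-g^\lambda)\,d\nu(y).$$
The measure $\nu$ is supported in a cap of radius $\lesssim R$. It is $O(\lambda^dL^{-2})$ on bumps of size $1$ at scale $\lambda$. The integral of $|z|^{-s}$ over such a cap is $O(R)$. A partition of unity therefore shows that $h'$ has size $L^{-2}R=\varepsilon L$ at scale $\lambda$. Together with (13), this gives
$$|\nu(2h_\lambda+h')|\lesssim R^dL^{-2}\cdot\varepsilon L=\mathrm{err}.$$

*Short range.* Expand $F=(1-\psi)f+\psi f'$. If $x\notin\Omega$ and $|z|\le2\lambda$, then $\psi(x)=\psi(y)\in\{0,1\}$. So (12) gives
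$$\langle g^\lambda;F,F\rangle=e(1-\psi)+e_\Phi(\psi)+O(\mathrm{err}).$$
Since $\langle g^\lambda\rangle=e(1-\psi)+e(\psi)$, the lemma follows from (14). ∎

### Constant pressure

For a rotation $O$ we have $e_O(\psi)=e(\psi\circ O)$. Applying Lemma 10 in both directions gives $e(\psi)=e(\psi\circ O)+O(\mathrm{err})$. Averaging over rotations,
$$e(\psi)=e(1)\int\psi\,d\sigma+O(\mathrm{err})\qquad\text{for every window }\psi.\tag{15}$$
For any smooth map $w:S\to\mathbb R^{d+1}$, put
$$\mathcal T_\psi(w)=\big\langle\psi(x)\,\nabla g^\lambda(z)\cdot(w(x)-w(y))\big\rangle .$$

*Shears.* Let $u$ be a divergence-free tangent field of size $1$ at scale $1$, with flow $\Phi_\tau$. For $|\tau|\le1$ put
$$q(\tau)=\langle\psi(x)\,g^\lambda(\Phi_\tau x-\Phi_\tau y)\rangle=e_{\Phi_\tau}(\psi\circ\Phi_\tau^{-1}).$$
Lemma 10 and (15) give $q(\tau)\ge q(0)-C\,\mathrm{err}$. By (12), $|q''|\lesssim\varepsilon R^d$. Taking $\tau=\pm L^{-1/2}$ yields
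$$|\mathcal T_\psi(u)|=|q'(0)|\lesssim\varepsilon R^dL^{-1/2}.\tag{16}$$

*Dilation.* We have $z\cdot\nabla g^\lambda=-sg^\lambda+g\,z\cdot\nabla\theta_\lambda$. By Lemma 3(b), the last term contributes $O(R^d\varepsilon^2/\lambda)$. Thus
$$\mathcal T_\psi(\mathrm{id})=-s\,e(\psi)+O(\mathrm{err}).\tag{17}$$

*General fields.* Let $v$ be a $\rho$-field. Let $\psi_p$ be the radial window centred at $p$ with a fixed profile, equal to $1$ up to distance $R$ and to $0$ beyond $R+\lambda$. Its integral $a_0\asymp R^d$ does not depend on $p$.

Put $c_p=\operatorname{div}v(p)/d$. There is a divergence-free field $u$ of size $1$ at scale $1$ with $u(p)=v(p)$ and covariant derivative $\nabla u(p)=\nabla v(p)-c_p\mathrm{Id}$. Indeed, rotations realize the value and the antisymmetric part. In coordinates with $p=e_3$, the field
$$x\times\nabla(x_1x_2)=(-x_1x_3,\ x_2x_3,\ x_1^2-x_2^2)$$
vanishes at $p$ and has derivative $\operatorname{diag}(-1,1,0,\dots,0)$ there. Rotations of this matrix span the traceless symmetric matrices.

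The remainder $w=v-u-c_p\,\mathrm{id}$ has zero differential at $p$. Within distance $CR$ of $p$ it therefore satisfies $|\nabla w|\lesssim R/\rho=1/L$. For $j\ge2$ it satisfies $|\nabla^jw|\lesssim\rho^{1-j}\lesssim L^{-1}\lambda^{1-j}$. By (12), $|\mathcal T_{\psi_p}(w)|\lesssim\mathrm{err}$. Combining this with (15), (16) and (17),
$$\mathcal T_{\psi_p}(v)=-\tfrac sd\,e(1)\,a_0\operatorname{div}v(p)+O(\varepsilon R^dL^{-1/2}).$$
Both the left side and the main term vanish for $p$ outside a cap of radius $C\rho$. Integrate over $p$, using $\int\psi_p(x)\,d\sigma(p)=a_0$ and $\int\operatorname{div}v\,d\sigma=0$. We obtain
$$|\langle Vg^\lambda\rangle|\lesssim\varepsilon\rho^dL^{-1/2}.$$

Finally, the kernel $V(g-g^\lambda)$ vanishes for $|z|<\lambda$. The estimates in steps (ii) and (iii) of Proposition 9, which for $\rho\ge\ell$ use only Lemma 3, apply to it with $\ell=\varepsilon$. They give
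$$|\langle V(g-g^\lambda)\rangle|\lesssim\rho^d\Big(\sum_{r\ge\lambda}\varepsilon^2/r+\varepsilon^2/\rho\Big)\lesssim\varepsilon\rho^dL^{-2}.$$
By (3), $b(\rho)\lesssim(\varepsilon/\rho)L^{-1/2}=(\varepsilon/\rho)^{9/8}$. This is (11). The sum in (10) is now $O(\varepsilon)$, which proves Theorem 2. ∎
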